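\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{remark}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Non-planar entire harmonic maps from $\R^3$ to $S^2$\\ with linear energy growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each rational function defines a smooth harmonic map $\R^3\to S^2$ which is constant in one direction and whose energy in the ball of radius $R$ grows linearly in $R$. We show that there are other smooth harmonic maps with this growth, so the Bernstein property fails in this class. For every large integer $k$ we construct a $k$-equivariant example of density $32\pi k$ at infinity. It consists of two nested twisted tubes of opposite degrees. Its gradient decays like $|x|^{-1}(\log|x|)^{\gamma_k}$ with $\gamma_k\to0$, whereas the decay $|x|^{-1}$ forces a harmonic map to be constant.
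\end{abstract}

\section{Introduction}

A smooth map $u:\R^3\to S^2\subset\R^3$ is harmonic if it is a critical point of the Dirichlet energy, that is, if
\begin{equation}\label{eq:hm}
\Delta u+|\nabla u|^2u=0 .
\end{equation}
By the monotonicity formula the density at infinity
\[
\Theta(u)=\lim_{R\to\infty}\frac1R\int_{B_R}|\nabla u|^2\,dx
\]
exists in $[0,\infty]$ and vanishes only for constant maps. Linear growth of the energy is thus the slowest possible. It is also the growth relevant to regularity theory: if a sequence of harmonic maps of bounded energy loses compactness in the interior, rescaling at the scale of the gradient produces a smooth entire solution with $0<\Theta<\infty$.

The basic examples are \emph{planar}. After a rotation they have the form $u(x)=f(x_1+ix_2)$ with $f$ rational or anti-rational, and $\Theta=16\pi|\deg f|$. The Bernstein problem for \eqref{eq:hm} asks whether every smooth solution with $\Theta<\infty$ is planar. Some growth assumption is needed here, since a great circle composed with any harmonic function solves \eqref{eq:hm}.

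The general theory of maps with $\Theta<\infty$ is due to Lin \cite{Lin} and Lin and Rivi\`ere \cite{LR}. A blow-down consists of a homogeneous harmonic map and a balanced family of rays carrying quantized energy. Rigidity is known under additional assumptions. A smooth entire minimizer is constant, since nonconstant minimizing tangent maps have degree $\pm1$ \cite{BCL}. An entire harmonic morphism factors through an orthogonal projection, by the Bernstein theorem of Baird and Wood \cite{BW88}. Concentration along a line has been studied mainly on bounded domains. It occurs at the degree zero singularities of Hardt, Lin and Poon \cite{HLP} and in the analysis of the relaxed energy \cite{TZZ}. Jiang, Li and Yu \cite{JLY} recently used bubbles whose scale varies along an axis to prescribe singular sets, for a target metric adapted to the map. To our knowledge the planar maps have remained the only known smooth solutions of \eqref{eq:hm} with $\Theta<\infty$. We answer the Bernstein problem in the negative.

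\begin{Thm}\label{th:main}
For every sufficiently large integer $k$ there is a smooth harmonic map $u:\R^3\to S^2$ with the following properties.
\begin{enumerate}
\item[(i)] $\Theta(u)=32\pi k$.
\item[(ii)] There is a constant $C_k$ such that, for all large $R$,
\[
C_k^{-1}\frac{(\log R)^{\gamma_k}}{R}\le\max_{|x|=R}|\nabla u|\le C_k\frac{(\log R)^{\gamma_k}}{R},
\qquad \gamma_k=\frac{3k-2}{2(k-1)(k-2)} .
\]
\item[(iii)] As $R\to\infty$, the maps $u(R\,\cdot)$ converge to a constant locally uniformly off the $x_3$-axis, and their energy measures converge to $16\pi k$ times the length measure of that axis.
\end{enumerate}
By (ii), no nonzero translation leaves $u$ invariant. In particular $u$ is not planar.
\end{Thm}

\begin{remark}
A smooth solution with $|\nabla u|\le C/|x|$ is constant, by the following standard argument. Its blow-downs subconverge in $C^1_{loc}(\R^3\setminus\{0\})$ to a homogeneous map. This is a harmonic map $S^2\to S^2$ of degree zero, hence a constant, and so $\Theta=0$. Since $\gamma_k\to0$, Theorem~\ref{th:main} shows that this Liouville theorem fails under the bound $C|x|^{-1}(\log|x|)^{\delta}$, for every $\delta>0$.
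\end{remark}

\begin{remark}
The maps are $k$-equivariant: a rotation by $\theta$ about the $x_3$-axis rotates the image by $k\theta$. Different values of $k$ give different densities, so there are infinitely many examples modulo isometries and dilations. The largeness of $k$ is essential to our construction, and we do not determine the least density of a non-planar solution.
\end{remark}

\begin{remark}
The proof uses a Lyapunov--Schmidt reduction of the type developed for the Allen--Cahn equation in \cite{dPKW}. The interaction of nested bubbles is a complex version of the law known for equivariant flows \cite{JL,KM}. The unstable directions are removed by a topological choice of finitely many parameters, as in the work of Herrero and Vel\'azquez \cite{HV} and, for harmonic maps, Biernat and Seki \cite{BS}. The new ingredient is the twisted core described in the next section, which joins the two ends of the axis without a singularity.
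\end{remark}

\section{Formal derivation of the solution}\label{sec:formal}

This section only motivates the construction. Write $x_1+ix_2=re^{i\theta}$ and use the stereographic coordinate $W$ on the target, so that $u=(2W,1-|W|^2)/(1+|W|^2)$. Near the axis we look for a map of the form
\[
W\approx\frac{e^{ik\theta}}{(r/2a_2)^k+(2\bar a_1/r)^k},\qquad 0<|a_1|<|a_2|,
\]
where $a_1,a_2$ are slowly varying complex functions of the height $y$. On a horizontal plane this is a pair of bubbles of degrees $\pm k$ and radii $2|a_j|$. We impose $a_j(-y)=\overline{a_j(y)}$. The solvability conditions, computed in Lemma~\ref{lem:proj}, are $P_1=P_2=0$, where
\begin{equation}\label{eq:P}
P_1=\bar a_1a_1''+\kappa\bar N_1,\qquad P_2=\bar a_2a_2''-\kappa\bar N_1+\kappa\bar N_2,
\end{equation}
\begin{equation}\label{eq:N}
N_1=\Big(\frac{a_1}{a_2}\Big)^k,\qquad N_2=\frac{a_2^{2k}}{(1+y^2)^k},\qquad \kappa=\frac{k^2}{\pi}\sin\frac\pi k .
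\end{equation}
The term $N_1$ couples the two tubes. The term $N_2$ couples the upper and lower halves of the outer tube through the surrounding space.

For large $y$ we have $a_j\approx ya_j'$, and the slopes evolve slowly in $\log y$. If $N_1$ and $N_2$ are positive, both slopes tend to zero like powers of $\log y$ and the tubes stay thin. Positivity is unstable, however, so the arguments of $N_1$ and $N_2$ impose two conditions on the solution in the core $y=O(1)$.

A single tube does not provide a parameter for meeting its condition. It is close to $a_2=\eps(1+iy)$, and for even $k$ the small force $N_2$ bends this line away from the required direction. The inner tube serves to deflect the outer one by an adjustable angle. An angle of order $1/k$ already turns $N_2$ through a full circle, so for large $k$ a weak encounter suffices and can be computed. The initial twist of the inner tube is the second parameter.

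\section{Preliminaries}

Throughout, $k$ is large and
\[
\eps=k^{-k/40}.
\]
The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants, and $o(1)$ tends to zero as $k\to\infty$, uniformly in all other variables. We write $f\lesssim g$ or $f=O_*(g)$ if $|f|\le C^kg$. From now on $f\approx g$ means $f\lesssim g\lesssim f$. Such losses are harmless because $C^k\eps^c\to0$ for each fixed $c>0$. The symbol $\asymp_k$ denotes comparability with constants depending on $k$.

We use oblate spheroidal coordinates $(s,t)\in\R^2$,
\[
r=\frac{\cosh s}{\cosh t},\qquad x_3=\sinh s\tanh t,\qquad y=\sinh s,\qquad \tau=kt,\qquad\vartheta=k\theta .
\]
They cover the half-plane $r>0$ twice, with $(s,t)\sim(-s,-t)$. The origin corresponds to the circle $r=1$, $x_3=0$, and $t=\pm\infty$ to the axis. Put
\[
h=k^{-1}\sech t,\qquad m=\sech s\,\sech t,\qquad \omega^2=h^2(y^2+\tanh^2t).
\]
Then $|x|^2=y^2+\sech^2t$, $dx=k\omega^2\,d\tau\,dy\,d\theta$, and
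\begin{equation}\label{eq:lap}
\omega^2\Delta=\D+(1-m^2)\partial_\vartheta^2,\qquad
\D=\partial_\tau^2+h^2(\partial_s^2+\tanh s\,\partial_s).
\end{equation}
For one-forms we use the corresponding complex bilinear product
\[
\alpha\cdot\beta=\alpha_\tau\beta_\tau+h^2\alpha_s\beta_s+(1-m^2)\alpha_\vartheta\beta_\vartheta,
\]
and for functions we set $|\psi|_1=|\psi|+|\psi_\tau|+h|\psi_s|$. Primes denote $d/dy$ and dots denote $d/ds$. We call $f$ \emph{symmetric} if $f(-s,\tau)=f(s,-\tau)=\overline{f(s,\tau)}$. Symmetric functions descend to the half-plane.

A \emph{path} is a pair $\rho=(\rho_1,\rho_2)$ of nowhere vanishing functions in $W^{2,\infty}_{loc}(\R;\mathbb C)$ with $\rho_j(-s)=\overline{\rho_j(s)}$. We put $a_j=\rho_j\cosh s$ and $\xi_j=\dot\rho_j/\rho_j$, and define $P_j,N_j$ by \eqref{eq:P} and \eqref{eq:N}. Thus $N_1=(\rho_1/\rho_2)^k$, $N_2=\rho_2^{2k}$, and
\begin{equation}\label{eq:axi}
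a_j'=\rho_j(\xi_j+\tanh s),\qquad
\bar a_ja_j''=|\rho_j|^2(\dot\xi_j+\xi_j^2+\xi_j\tanh s+\sech^2s).
\end{equation}
The sizes of the forces on the two tubes are measured by
\[
F_1=\eps^2e^{-|s|}+|N_1|,\qquad F=F_2=F_1+|N_2| .
\]

\begin{Def}
A path is \emph{admissible} if
\begin{align}
&|\rho_1|\le|\rho_2|\lesssim\eps,\qquad F\lesssim|\rho_1|^2,\tag{A1}\\
&|\rho_j|^2(|\xi_j|+|\dot\xi_j|)\lesssim F_j,\tag{A2}\\
&F(s')\lesssim F(s)e^{|s-s'|},\tag{A3}\\
&F^{9/8}\lesssim F_1.\tag{A4}
\end{align}
The implicit constants are fixed to be those obtained in Sections~\ref{sec:short} and~\ref{sec:long}, which do not use Sections~\ref{sec:approx} and~\ref{sec:corr}.
\end{Def}

In particular $F\lesssim\eps^2$ and $|\xi_j|+|\dot\xi_j|\lesssim1$ for an admissible path. Writing $f^*(s,\tau)=\overline{f(s,-\tau)}$, define
\[
p=\rho_2^ke^\tau,\quad q=\rho_1^ke^\tau,\quad v=p\bar q,\qquad
A=p+p^*,\quad B=1+v+v^*,\quad n=|A|^2+|B|^2 .
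\]
The functions $A$ and $B$ are symmetric, and $n>0$ by \eqref{eq:n} below. The approximate solution $U$ is the map with stereographic coordinate
\[
W=e^{i\vartheta}A/B .
\]
Its transition layers are centered at $\tau_j=-k\log|\rho_j|$ for $j=1,2$, and at $\tau_3=-\tau_2$, $\tau_4=-\tau_1$. We put
\[
\sigma_j=\tau-\tau_j,\qquad Z_j=\sech\sigma_j ,
\]
and note that
\begin{equation}\label{eq:sep}
e^{-|\tau_i-\tau_j|}\le F\quad(i\ne j),\qquad h\le|\rho_j|e^{-\sigma_j/k}\quad(j=1,2).
\end{equation}

The unit tangent field $\mathbf e=\frac n{2B^2}e^{i\vartheta}\partial_W$ along $U$ extends across the zeros of $B$, as one sees in the chart $1/W$. Using the complex structure of $S^2$, write $dU=\beta\,\mathbf e$ and $\nabla\mathbf e=i\alpha\,\mathbf e$. Then
\begin{equation}\label{eq:ab}
\beta=\frac2n(B\,dA-A\,dB+iAB\,d\vartheta),\qquad
\alpha=\frac{(|B|^2-|A|^2)\,d\vartheta-2\im(\bar A\,dA+\bar B\,dB)}n .
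\end{equation}
With $D=d+i\alpha$, the tension field of $U$ is $\omega^{-2}T\mathbf e$, where
\begin{equation}\label{eq:T}
T=D_\tau\beta_\tau+h^2(D_s\beta_s+\tanh s\,\beta_s)+i(1-m^2)\alpha_\vartheta\beta_\vartheta .
\end{equation}

We seek the solution in the form
\begin{equation}\label{eq:u}
u=V/|V|,\qquad V=U+\psi\,\mathbf e,\qquad\psi=\psi(s,\tau)\in\mathbb C .
\end{equation}
This map is harmonic exactly when $\Delta V-\nabla\log|V|^2\cdot\nabla V$ is parallel to $V$. Separating the components tangent and normal to $S^2$ at $U$ turns this condition into
\begin{equation}\label{eq:psi}
T+\mathcal J\psi+Q(\psi)=0,
\end{equation}
where
\begin{align*}
\mathcal J\psi&=D_\tau^2\psi+h^2(D_s^2\psi+\tanh s\,D_s\psi)-(1-m^2)\alpha_\vartheta^2\psi+\tfrac12(\beta\cdot\bar\beta)\psi-\tfrac12(\beta\cdot\beta)\bar\psi,\\
Q(\psi)&=\re(2D\psi\cdot\bar\beta+\psi\bar T)\,\psi-d\log(1+|\psi|^2)\cdot\big(\beta+D\psi+\re(\psi\bar\beta)\psi\big).
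\end{align*}
Equation \eqref{eq:psi} is invariant under $\psi\mapsto\psi^*$ and under $\psi(s,\tau)\mapsto\overline{\psi(-s,\tau)}$.

\section{Proof of the main result}

The first ingredient reduces \eqref{eq:psi} to a small nonlocal perturbation of the system $P_1=P_2=0$. It is proved in Sections~\ref{sec:approx} and~\ref{sec:corr}.

\begin{Prop}\label{prop:red}
To each admissible path $\rho$ one can assign a symmetric function $\psi\in W^{2,4}_{loc}(\R^2)$ with $|\psi|_1\lesssim F$, and functions $\mathcal E_1[\rho],\mathcal E_2[\rho]\in L^\infty(0,\infty)$ bounded by $\eps^{1/5}$, with the following properties.
\begin{enumerate}
\item[(a)] If $P_j=F_j\,\mathcal E_j[\rho]$ for a.e.\ $s>0$ and $j=1,2$, then $\psi$ solves \eqref{eq:psi}.
\item[(b)] The map $\rho\mapsto\mathcal E[\rho]$ is continuous from the $C^1_{loc}$ topology to the weak-$*$ topology.
\end{enumerate}
\end{Prop}

We first treat the errors as given functions $E=(E_1,E_2)$ in
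\[
\mathcal B=\{E\in L^\infty((0,\infty);\mathbb C^2):\ |E_j|\le\eps^{1/5}\}.
\]
Let $c_*\in[2\pi,4\pi)$ satisfy $c_*\equiv k\pi/2$ modulo $2\pi$. The shooting parameters $c=(c_1,c_2)$ range over
\[
\mathcal C=[1,20]\times[c_*-1,c_*+1].
\]
In particular $5<c_2<14$. Set
\begin{equation}\label{eq:par}
\lambda=\Big(\frac{2c_2}{\sqrt\pi}\Big)^{1/2}k^{3/10},\qquad
\mu=\Big(\frac{\lambda\eps^2}\kappa\Big)^{1/(k-2)},\qquad
\eta=\frac\lambda k+c_1k^{-9/10},
\end{equation}
so that $\mu=(1+o(1))k^{-1/20}$. We prescribe
\begin{equation}\label{eq:data}
a_1(0)=\mu\eps,\quad a_1'(0)=i\eta\mu\eps,\qquad a_2(0)=\eps,\quad a_2'(0)=i\eps ,
\end{equation}
and solve
\begin{equation}\label{eq:ode}
\bar a_1a_1''=-\kappa M_1+F_1E_1,\qquad \bar a_2a_2''=\kappa M_1-\kappa M_2+F_2E_2 .
\end{equation}
Here $M_j=\bar N_j$ for $s\le s_0:=k^3$. For $s>s_0$ we truncate the unstable phases by setting
\[
M_j=\bar N_j\,e^{i(\delta_j-\chi(\delta_j))},
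\]
where $\chi$ is the nearest point projection of $\R$ onto $[-\frac1{10},\frac1{10}]$ and
\[
\delta_1=k(\arg a_1'-\arg a_2')-2\pi\lfloor k/8\rfloor,\qquad
\delta_2=2k\arg a_2'-(k\pi-2c_*).
\]
The arguments are taken continuous on $[s_0,\infty)$, with values in $(0,\pi)$ at $s_0$. The two subtracted constants belong to $2\pi\mathbb Z$. The second ingredient is proved in Sections~\ref{sec:short} and~\ref{sec:long}.

\begin{Prop}\label{prop:ode}
For every $(c,E)\in\mathcal C\times\mathcal B$ the solution of \eqref{eq:data}, \eqref{eq:ode} exists for all $s\ge0$, and its extension by $a_j(-y)=\overline{a_j(y)}$ defines an admissible path. Moreover:
\begin{enumerate}
\item[(a)] $\delta_1(s_0)=k\big(\frac\pi4-\arctan\frac{c_1}{c_2}+o(1)\big)$ and $\delta_2(s_0)=2(c_*-c_2)+o(1)$;
\item[(b)] neither of the functions $\delta_j-\chi(\delta_j)$ takes both signs on $[s_0,\infty)$;
\item[(c)] $|\rho_1|\asymp_ks^{-\gamma_k}$ and $|\rho_2|\asymp_ks^{-1/(2k-2)}$ for $s\ge s_0$.
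\end{enumerate}
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{Choice of the parameters.} With the weak-$*$ topology, $\mathcal B$ is compact, convex and metrizable. The system \eqref{eq:ode} is affine in $E$ and locally Lipschitz in the unknowns. By the Arzel\`a--Ascoli theorem and uniqueness, its solution $\rho(c,E)$ depends continuously on $(c,E)$ in $C^1_{loc}$. Hence the functions
\[
G_j(c,E)=\int_{s_0}^\infty e^{-s}\arctan\big(\delta_j-\chi(\delta_j)\big)\,ds
\]
are continuous. By Proposition~\ref{prop:ode}(a) and (b), $G_j>0$ when $c_j$ is at the lower end of its range, and $G_j<0$ when it is at the upper end. By (b), $G_j=0$ only if $\delta_j\equiv\chi(\delta_j)$.

Let $\mathrm{pr}$ be the nearest point projection onto $\mathcal C$. By the Schauder--Tychonoff theorem, the continuous map
\[
(c,E)\longmapsto\big(\mathrm{pr}(c+G(c,E)),\ \mathcal E[\rho(c,E)]\big)
\]
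of $\mathcal C\times\mathcal B$ into itself has a fixed point. The signs of $G_j$ exclude $c\in\partial\mathcal C$, so $G=0$ at this point. The truncation is therefore inactive, and \eqref{eq:ode} says that $P_j=F_j\mathcal E_j[\rho]$. Proposition~\ref{prop:red} gives a symmetric solution of \eqref{eq:psi}. The map $u$ in \eqref{eq:u} is then well defined and continuous off the axis. It is smooth and harmonic off the axis and the circle $r=1$, $x_3=0$.

\emph{Regularity.} By Lemma~\ref{lem:coef} below and the bound on $\psi$, the scaled energy density $H=\omega^2|\nabla u|^2$ satisfies
\begin{equation}\label{eq:H}
H=2\sum_{j=1}^4Z_j^2+O_*(F^{1/2}).
\end{equation}
Write $u=(e^{i\vartheta}u_\perp,u_3)$. By \eqref{eq:hm} and \eqref{eq:lap},
\[
\D u_\perp=(1-m^2-H)u_\perp .
\]
In the region $\sigma_1\ge3$ we have $h+m\lesssim\eps$. There the coefficient on the right is at least $\frac12$, and $\D e^{-\sigma_1/2}=(\frac14+o(1))e^{-\sigma_1/2}$. The maximum principle for bounded solutions gives $|u_\perp|\le Ce^{-\sigma_1/2}$. Interior estimates, on rectangles of size $h$ in $s$ and $1$ in $\tau$, give the same bound for $|u_\perp|_1$. Since $U\to(0,0,1)$ as $\tau\to\infty$, it follows that $u\to(0,0,1)$ at the axis and that
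\begin{equation}\label{eq:Hdecay}
H\le C\min(1,e^{-\sigma_1})\qquad(\tau\ge0).
\end{equation}
For $\tau\ge0$ the function $\cosh t$ is comparable to $|\rho_1|^{-1}e^{\sigma_1/k}$. Using the symmetry we obtain, for all $\tau$,
\begin{equation}\label{eq:grad}
|\nabla u|^2\le\frac{Ck^2}{|\rho_1|^2(y^2+\tanh^2t)} .
\end{equation}
By \eqref{eq:H}, the reverse inequality holds with another constant where $\sigma_1=0$. Also
\begin{equation}\label{eq:meas}
|\nabla u|^2dx=kH\,d\tau\,dy\,d\theta .
\end{equation}
Thus $u$ is continuous on $\R^3$ and has locally finite energy. The axis and the circle have zero capacity, so $u$ is weakly harmonic on $\R^3$. A continuous weakly harmonic map is smooth (see \cite{LW}).

\emph{Asymptotics.} We may parametrize $\R^3$ by $s\ge0$. On a large sphere $|x|=R$ we have $y=R+O(1)$ and $s=\log R+O(1)$, and this sphere meets the set $\sigma_1=0$. So (ii) follows from \eqref{eq:grad}, its reverse, and Proposition~\ref{prop:ode}(c).

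By (A1), $\tau_1F^{1/2}\to0$ as $s\to\infty$. Using \eqref{eq:H} for $|\tau|\le2\tau_1$ and \eqref{eq:Hdecay} elsewhere, we find that the integral of $H$ over each half-line $\pm\tau>0$ tends to $8$. By \eqref{eq:meas}, $\Theta(u)=2\pi k\cdot16$, which is (i). Finally, for bounded $t$ and $s\to\infty$ we have $W\to0$, $\psi\to0$ and $H\to0$. Hence the rescaled maps converge to $(0,0,1)$ off the axis, and each half-axis receives the energy $2\pi k\cdot8$ per unit length. This proves (iii).
\end{proof}

\section{Estimates for the approximate solution}\label{sec:approx}

In this section and the next, $\rho$ is an admissible path.

\begin{Lem}\label{lem:coef}
We have $|T|\lesssim F$ and
\[
|\alpha_\tau|+|\partial_\tau\alpha_\tau|+h(|\alpha_s|+|\beta_s|)+h^2|\partial_s\alpha_s|+m^2|\beta_\vartheta|
+|\beta_\tau^2+\beta_\vartheta^2|+\Big||\beta_\vartheta|^2-\sum_jZ_j^2\Big|\lesssim F^{1/2}.
\]
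\end{Lem}

\begin{proof}
By symmetry we may assume $\tau\ge0$. We have $q=N_1p$, $v=\bar N_1|p|^2$ and $\bar pp^*=\bar N_2$. Also
\[
|p^*|\le\min(|p|,F^{1/2}),\qquad |v^*|\le\min(|v|,F^2).
\]
Consequently
\begin{equation}\label{eq:n}
n=(1+|p|^2)(1+|q|^2)(1+O(F)).
\end{equation}
Since $|p|=e^{\sigma_2}$ and $|q|=e^{\sigma_1}$, this gives
\[
2|p|/n=Z_2+O(F),\qquad 2|pv|/n=Z_1+O(F).
\]
Moreover $Z_1Z_2\le4F$ and $Z_3,Z_4\le2F^{1/2}$. By \eqref{eq:ab},
\[
\beta_\tau=2(p-pv)/n+O(F^{1/2}),\qquad \beta_\vartheta=2i(p+pv)/n+O(F^{1/2}),
\]
which bounds the last two terms in the statement. Next, $\im(\bar AA_\tau)=2\im N_2$, while $\im(\bar BB_\tau)$ and its $\tau$-derivative are $O(Fn)$. Hence $|\alpha_\tau|+|\partial_\tau\alpha_\tau|\le CF$.

By (A2) and \eqref{eq:n}, for $l=1,2$,
\[
n^{-1/2}\big(|\partial_s^lA|+|\partial_s^lB|\big)\lesssim\sum_{j=1}^2\frac F{|\rho_j|^2}\min(1,e^{\sigma_j}).
\]
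By \eqref{eq:sep} and (A1), the right side is $\lesssim F^{1/2}/h$ and also $\lesssim F/h^2$. Therefore
\[
h(|\alpha_s|+|\beta_s|)\lesssim F^{1/2},\qquad h^2(|\partial_s\alpha_s|+|D_s\beta_s|+|\beta_s|)\lesssim F .
\]
Similarly $m^2|\beta_\vartheta|\lesssim e^{-2|s|}h^2\min(1,e^{\sigma_2})\lesssim F$.

It remains to bound the part $T_0=D_\tau\beta_\tau+i\alpha_\vartheta\beta_\vartheta$ of \eqref{eq:T}. From \eqref{eq:ab},
\[
\tfrac12n^2T_0=n(BA_{\tau\tau}-AB_{\tau\tau})-2(BA_\tau-AB_\tau)(\bar AA_\tau+\bar BB_\tau)-AB(|B|^2-|A|^2).
\]
This is a quartic form in $p,p^*,1,v,v^*$ and their conjugates, each of which is $O(n^{1/2})$. Substituting $A=p$, $B=1+v$ gives $-8pv(1+\bar v)$. Substituting $A=p+p^*$, $B=1$ gives $8\bar App^*$. Both are $O(Fn^2)$, and the terms common to the two substitutions add up to zero. Every other term contains, up to conjugations, the factor $v^*$ or the product $p^*v$. Since $|p^*v|=|N_1N_2p|$, such terms are $O(F^2n^2)$. Hence $|T_0|\le CF$.
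\end{proof}

\begin{Lem}\label{lem:proj}
There are unimodular factors $\iota_1,\iota_2$, depending continuously on $\rho(s)$, such that
\begin{align*}
\frac{\kappa\iota_1}8\int_\R\bar TZ_1\,d\tau&=P_1+O_*(\eps^2F_1+F^{5/4}),\\
\frac{\kappa\iota_2}8\int_\R TZ_2\,d\tau&=P_2+O_*(\eps^2F_2+F^{5/4}).
\end{align*}
\end{Lem}

\begin{proof}
Fix $j\in\{1,2\}$ and write $\sigma=\sigma_j$. Let $I$ be the interval on which $e^{|\sigma|}\le F^{-1/4}$. It lies in $\tau>0$. Since $|T|\lesssim F$, its complement contributes $O_*(F^{5/4})$.

On $I$ neither $A$ nor $B$ vanishes. With $X=\log(A/B)$, formulas \eqref{eq:ab} and \eqref{eq:T} become
\[
T=\frac{2AB}n\,\mathcal T(X),\qquad
\mathcal T(X)=\D X-\tanh(\re X)\,(X_\tau^2+h^2X_s^2-1+m^2).
\]
Note that $\mathcal T(-\bar X)=-\overline{\mathcal T(X)}$. Put $X_2=X$ and $X_1=-\bar X$. Then $X_j=\tau+k\log\rho_j+Y_j$, where
\[
Y_2=\log\frac{1+p^*/p}{1+v+v^*},\qquad \bar Y_1=\log\frac{1+(1+v^*)/v}{1+p^*/p}.
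\]
Expanding the logarithms gives
\[
Y_j=S_j^-e^{-2\sigma}-S_j^+e^{2\sigma}+O(F^2e^{4|\sigma|}),
\]
together with two $\tau$-derivatives, where $(S_2^-,S_2^+)=(\bar N_2,\bar N_1)$ and $(S_1^-,S_1^+)=(\bar N_1,0)$. The numerators and denominators inside these logarithms are $1+O(F^{1/2})$. Hence $2AB/n$ equals $Z_j(1+O(F^{1/2}))$ times the phase of $p$ if $j=2$, or of $pv$ if $j=1$. These phases do not depend on $\tau$.

We also have
\[
h^2(|\partial_sY_j|+|\partial_s^2Y_j|)\lesssim F^{7/4}e^{3|\sigma|}.
\]
Indeed, (A2) and \eqref{eq:sep} give the better bound $F^2e^{3|\sigma|}$ for all terms except those of $Y_2$ in which $\rho_1$ is differentiated. Those are bounded by $F|\rho_2/\rho_1|^2|N_1|e^{3|\sigma|}=F|N_1|^{1-2/k}e^{3|\sigma|}$, up to a factor $C^k$.

Inserting these expansions, we find on $I$
\begin{align*}
\mathcal T(X_j)={}&4S_j^-(1-\tanh\sigma)-4S_j^+(1+\tanh\sigma)\\
&+h^2\big[k(\dot\xi_j+\xi_j\tanh s)-k^2(\xi_j^2+\sech^2s)\tanh\sigma\big]+O_*(F^{7/4}e^{3|\sigma|}).
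\end{align*}
We multiply by $\sech^2\sigma$ and integrate over $I$. The remainder contributes $O_*(F^{3/2})$. The explicit terms can be integrated over $\R$ at the cost of $O_*(F^{5/4})$. The first line then gives $8(S_j^--S_j^+)$. In the second line we use
\[
k^2h^2=4|\rho_j|^2e^{-2\sigma/k}+O(|\rho_j|^4e^{-4\sigma/k})
\]
and the integrals
\[
\int_\R e^{-2\sigma/k}\sech^2\sigma\,d\sigma=\frac{2k}\kappa,\qquad
\int_\R e^{-2\sigma/k}\sech^2\sigma\tanh\sigma\,d\sigma=-\frac2\kappa .
\]
By \eqref{eq:axi} and (A2) the result is $\frac8\kappa\bar a_ja_j''+O_*(\eps^2F_j)$. Since $P_j=\bar a_ja_j''+\kappa(S_j^--S_j^+)$, the lemma follows.
\end{proof}

\section{Estimates for the correction}\label{sec:corr}

Since $\alpha_\vartheta^2=1-|\beta_\vartheta|^2$, Lemma~\ref{lem:coef} shows that $\mathcal J=L+K$, where
\begin{equation}\label{eq:L}
L=\D-1+m^2+2\sum_{j=1}^4Z_j^2,\qquad |K\psi|\lesssim F^{1/2}|\psi|_1 .
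\end{equation}
The functions $Z_j$ form an approximate kernel of $L$, which we remove by a penalty term. Let $h_j$ be the value of $h$ at $\tau=\tau_j$, and put $\hat Z_j=Z_jh^2/h_j^2$. Then $\hat Z_j\le2e^{-|\sigma_j|/2}$. Define
\[
g_j(s)=\int_\R\psi\hat Z_j\,d\tau,\qquad \Pi\psi=\sum_{j=1}^4g_jZ_j .
\]
We use the maximum principle and the interior $W^{2,4}$ estimates for strong solutions \cite[Chapter 9]{GT}.

\begin{Lem}\label{lem:lin}
For each $f\in L^\infty(\R^2)$ the equation $(L-\Pi)\psi=f$ has a unique bounded solution $\psi\in W^{2,4}_{loc}$. If $|f|\le F$, then $|\psi|_1\lesssim F$.
\end{Lem}

\begin{proof}
The operator is real, so we may take real functions. The operator $L-\Pi-\D$ is bounded on $L^\infty$ by an absolute constant. Fix a larger constant $\Lambda_0$. For $s_*\in\R$ put
\[
b=\cosh(s-s_*)\,(1+\sech4t).
\]
We claim that bounded solutions of $(L-\Pi-\Lambda)\psi=f$, with $0\le\Lambda\le\Lambda_0$, satisfy
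\begin{equation}\label{eq:apriori}
\|\psi/b\|_\infty\le Ck^2\|f/b\|_\infty .
\end{equation}

Otherwise there is a sequence of counterexamples with $k\to\infty$ such that $\phi=\psi/b$ has $\|\phi\|_\infty=1$, while $k^2\|f/b\|_\infty\to0$. The equation for $\phi$ is
\[
\D\phi+2\,d\log b\cdot d\phi-\mathcal V\phi=\frac{f+\Pi\psi}b,\qquad
\mathcal V=\Lambda+1-m^2-2\sum_jZ_j^2-\frac{\D b}b ,
\]
and $|\Pi\psi|/b\le C_1\sum Z_j$ for an absolute constant $C_1$.

We have $\D b/b=O(k^{-2})$ everywhere. The function $1+\sech4t$ has value $2$ and second derivative $-16$ at $t=0$. Hence $\D b/b\le-2k^{-2}$ on some fixed interval $|t|\le t_0$, on which also $Z_j\lesssim\eps$. For $|t|\ge t_0$ we have $1-m^2\ge\tanh^2t_0$. So there is an absolute constant $R_0$ such that
\[
\mathcal V\ge\max\Big(k^{-2},\,4C_1\sum_jZ_j\Big)\quad\text{on }\ \Omega=\{|\sigma_j|>R_0\text{ for all }j\}.
\]
On $\Omega$ the right side of the equation is thus at most $\mathcal V/2$ in absolute value. Applying the maximum principle to $\pm\phi-\delta(1+s^2+\tau^2)^{1/2}$ and letting $\delta\to0$, we get
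\[
\sup_\Omega|\phi|\le\max\big(\tfrac12,\sup_{\partial\Omega}|\phi|\big).
\]
Consequently $|\phi|\ge\frac34$ at a point $(s^\circ,\tau^\circ)$ where $|\sigma_j|\le R_0$ for some $j$.

Use the coordinates $x=(s-s^\circ)/h_j(s^\circ)$ and $\sigma=\tau-\tau_j(s^\circ)$. We have $h_j\lesssim\eps$, $|\dot\tau_j|\lesssim1$ and $|\partial_\tau\log h|\le1/k$. By \eqref{eq:sep} the other layers escape to infinity. A subsequence therefore converges in $C^1_{loc}$ to a bounded nonzero solution of
\[
\phi_{xx}+\phi_{\sigma\sigma}-(1+\Lambda-2\sech^2\sigma)\phi=g(x)\sech\sigma,\qquad g(x)=\int_\R\phi\sech\sigma\,d\sigma .
\]
Testing with $\sech\sigma$ gives $g_{xx}=(2+\Lambda)g$, so $g=0$. By the maximum principle, $\phi$ and its derivatives then decay exponentially in $\sigma$, uniformly in $x$. The operator $-\partial_\sigma^2+1-2\sech^2\sigma$ has spectrum $\{0\}\cup[1,\infty)$, with kernel spanned by $\sech\sigma$. Hence the bounded function $\Phi(x)=\int\phi^2\,d\sigma$ satisfies $\Phi_{xx}\ge2\Phi$ and vanishes. This contradiction proves \eqref{eq:apriori}.

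Varying $s_*$ in \eqref{eq:apriori} gives $\|\psi\|_\infty\le Ck^2\|f\|_\infty$. By exhaustion with discs and the maximum principle, $\D-\Lambda_0$ has an inverse on $L^\infty$ of norm at most $1/\Lambda_0$. So $L-\Pi-\Lambda_0$ is invertible, and the method of continuity in $\Lambda$ shows that $L-\Pi$ is invertible.

If $|f|\le F$, then \eqref{eq:apriori} with $s_*=s$, together with (A3), gives $|\psi|\lesssim F$. The derivative bounds follow from interior estimates on rectangles of size $h$ in $s$ and $1$ in $\tau$, on which $\D$ is uniformly elliptic after rescaling.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:red}]
Consider the map
\[
\psi\longmapsto-(L-\Pi)^{-1}\big(T+K\psi+Q(\psi)\big)
\]
on the ball of radius $\eps^{-1/2}$ in the space of $C^1$ functions with norm $\sup|\psi|_1/F$. Lemma~\ref{lem:coef} gives, on this ball,
\[
|Q(\psi)-Q(\tilde\psi)|\lesssim(|\psi|_1+|\tilde\psi|_1)\,|\psi-\tilde\psi|_1 .
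\]
By \eqref{eq:L} and Lemma~\ref{lem:lin}, the map has Lipschitz constant $\lesssim\eps$ and sends $0$ to an element of norm $\lesssim1$. It therefore has a unique fixed point $\psi$ in the ball, and $|\psi|_1\lesssim F$. Uniqueness implies that $\psi$ is symmetric. By construction,
\begin{equation}\label{eq:pen}
T+\mathcal J\psi+Q(\psi)=\Pi\psi .
\end{equation}

Multiply \eqref{eq:pen} by $Z_j$ and integrate in $\tau$. Using $(\partial_\tau^2-1+2Z_j^2)Z_j=0$ and $h^2Z_j=h_j^2\hat Z_j$, we obtain, in the sense of distributions,
\begin{equation}\label{eq:g}
-h_j^2(\ddot g_j+\tanh s\,\dot g_j)+\sum_{i=1}^4g_i\int Z_iZ_j\,d\tau=\mathcal R_j,
\end{equation}
where
\begin{align*}
\mathcal R_j={}&\int Z_j\Big(T+K\psi+Q(\psi)+m^2\psi+2\sum_{i\ne j}Z_i^2\psi\Big)d\tau\\
&-h_j^2\int\big(2\,\partial_s\hat Z_j\,\psi_s+(\partial_s^2\hat Z_j+\tanh s\,\partial_s\hat Z_j)\psi\big)\,d\tau .
\end{align*}
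For $j=1,2$, estimates \eqref{eq:sep} and (A2) give
\[
\int Z_j\Big(m^2+\sum_{i\ne j}Z_i^2\Big)d\tau\lesssim F,\qquad \int Z_jh\,d\tau\lesssim|\rho_j|,\qquad
|\partial_s\hat Z_j|+|\partial_s^2\hat Z_j|\lesssim\frac F{|\rho_j|^2}\hat Z_j .
\]
The second line of $\mathcal R_j$ is therefore $\lesssim F^2/|\rho_j|\lesssim F^{3/2}$, and
\[
\mathcal R_j=\int TZ_j\,d\tau+O_*(F^{3/2}).
\]
Define $\mathcal E_j$ by
\[
\frac{\kappa\iota_1}8\bar{\mathcal R}_1=P_1-F_1\mathcal E_1,\qquad \frac{\kappa\iota_2}8\mathcal R_2=P_2-F_2\mathcal E_2 .
\]
Lemma~\ref{lem:proj} and (A4) give $|\mathcal E_j|\lesssim\eps^2+F^{1/8}\lesssim\eps^{1/4}$. Hence $|\mathcal E_j|\le\eps^{1/5}$.

Under the hypothesis of (a), $\mathcal R_1=\mathcal R_2=0$ for $s>0$. By symmetry all four $\mathcal R_j$ then vanish on $\R$. The functions $g_j$ are bounded, $\int Z_j^2\,d\tau=2$, and $\int Z_iZ_j\,d\tau=o(1)$ for $i\ne j$. The maximum principle applied to \eqref{eq:g} yields
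\[
\max_j\|g_j\|_\infty\le o(1)\max_j\|g_j\|_\infty .
\]
Thus $\Pi\psi=0$, and \eqref{eq:pen} becomes \eqref{eq:psi}.

For (b), let admissible paths converge in $C^1_{loc}$ to an admissible path. By (A2) their second derivatives converge locally in the weak-$*$ sense. The corresponding functions $\psi$ are bounded in $W^{2,4}_{loc}$, so they subconverge in $C^1_{loc}$. The second derivatives of $\rho$ enter \eqref{eq:pen}, $\mathcal R_j$ and $P_j$ only affinely, and the integrands decay exponentially in $\tau$, locally uniformly in $s$. We can therefore pass to the limit in all these expressions. The limit of the functions $\psi$ is the unique fixed point for the limiting path, and the functions $\mathcal E_j$ converge in the weak-$*$ sense.
\end{proof}

\section{A priori short range estimates}\label{sec:short}

We turn to Proposition~\ref{prop:ode}, beginning with the interval $0\le s\le s_0$. Put
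\[
a_1=\mu\eps w_1,\qquad a_2=\eps w_2,\qquad N=(w_1/w_2)^k .
\]
Since $\kappa\mu^k=\lambda\mu^2\eps^2$, the problem becomes
\begin{equation}\label{eq:w}
\bar w_1w_1''=-\lambda\bar N+e_1,\qquad \bar w_2w_2''=\lambda\mu^2\bar N+e_2,
\end{equation}
with $w_1(0)=w_2(0)=1$, $w_1'(0)=i\eta$ and $w_2'(0)=i$. Here
\[
e_1=\frac{F_1E_1}{\mu^2\eps^2},\qquad e_2=\frac{F_2E_2-\kappa\bar N_2}{\eps^2}.
\]

\begin{Lem}\label{lem:core}
The solution exists for $0\le s\le s_0$. On this interval $|N|\le C$, and $|w_1|$, $|w_2|$ are comparable, with absolute constants, to $1+k^{-9/10}y$ and $1+y$ respectively. For $y\ge y_1:=k^{-1/4}$,
\begin{equation}\label{eq:slopes}
w_1'=k^{-9/10}(-c_2+ic_1+o(1)),\qquad \re w_2'=\frac{c_2+o(1)}k,\qquad \im w_2'=1+o(1).
\end{equation}
\end{Lem}

\begin{proof}
We work on the maximal initial part of $[0,s_0]$ on which
\begin{equation}\label{eq:boot1}
|w_1'|+|w_2'-i|\le k^{-3/5},\qquad |w_1|\ge k^{-2}(1+y).
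\end{equation}
The first inequality gives
\begin{equation}\label{eq:gauss}
|N|=(1+y^2)^{-k/2}e^{O(k^{2/5}y)}\le Ce^{-ky^2/8}\quad(y\le1),\qquad |N|\le(3/4)^k\quad(y\ge1).
\end{equation}
It follows that $F\lesssim\eps^2$ and $|e_j|\lesssim\eps^{1/5}$. Since $\int dy/(1+y)\le Ck^3$ over our interval, the terms $e_j$ change $w_j'$ by $O(k^{-2})$ in total. By \eqref{eq:gauss}, the same holds for the terms containing $N$ in the region $y\ge y_1$. Also $N(y_1)=O(k^{-2})$. Rescaling $y$ by $\sqrt k$ and using dominated convergence, we get
\[
\int_0^{y_1}|N|\,dy=O(k^{-1/2}),\qquad \int_0^{y_1}|N|^2dy=\Big(\frac{\sqrt\pi}2+o(1)\Big)k^{-1/2}.
\]

On $[0,y_1]$ we exploit the oscillation of $N$. There $w_j=1+o(1)$, and $N'=k\zeta N$ with
\[
\zeta=\frac{w_1'}{w_1}-\frac{w_2'}{w_2}=-i+o(1).
\]
By \eqref{eq:w} and $\mu=o(1)$, both $\zeta'$ and $(1/(\zeta w_j))'$ are of the form $-(1+o(1))\lambda\bar N+O(1)$. Integration by parts gives, for $y\le y_1$,
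\begin{equation}\label{eq:parts}
\int_0^y\frac N{w_j}=\Big[\frac N{k\zeta w_j}\Big]_0^y+(1+o(1))\frac\lambda k\int_0^y|N|^2+O(k^{-3/2}).
\end{equation}
This is $O(1/k)$. Hence $|w_1'|+|w_2'-i|=O(k^{-7/10})$ throughout, which improves the first inequality in \eqref{eq:boot1}. In particular the interval extends beyond $y_1$.

Now take $y=y_1$ in \eqref{eq:parts}. We have $\zeta(0)=-i(1-\eta)$, and the last error term is negligible because $\lambda\to\infty$. By \eqref{eq:par},
\[
\lambda\int_0^{y_1}\frac{\bar N}{\bar w_j}=\frac{i\lambda}{k(1-\eta)}+(c_2+o(1))k^{-9/10}.
\]
Inserting this into \eqref{eq:w}, and using $\lambda\eta/k=O(k^{-7/5})$ and $\mu^2=(1+o(1))k^{-1/10}$, we obtain \eqref{eq:slopes}.

Finally, $w_1(y_1)=1+o(1)$. Since $c_1\ge1$, we have $|1+x(-c_2+ic_1)|\ge(1+x)/C$ for $x\ge0$. Integration of \eqref{eq:slopes} shows that $|w_1|$ is comparable to $1+k^{-9/10}y$. This improves the second inequality in \eqref{eq:boot1}, so both hold up to $s_0$.
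\end{proof}

By \eqref{eq:slopes}, at $s_0$ we have
\[
\arg a_1'=\pi-\arctan\frac{c_1}{c_2}+o(1),\qquad \arg a_2'=\frac\pi2-\frac{c_2+o(1)}k .
\]
This proves Proposition~\ref{prop:ode}(a).

\begin{Lem}\label{lem:shortadm}
On $[0,s_0]$ conditions (A1)--(A4) hold, and
\begin{equation}\label{eq:sizes}
|\rho_j|\approx\eps,\qquad F_1\approx F\approx\eps^2e^{-s}+\eps^{38}.
\end{equation}
\end{Lem}

\begin{proof}
Lemma~\ref{lem:core} gives $|\rho_j|\approx\eps$ and $|N_1|=\mu^k|N|\lesssim\eps^2$. In particular $|\rho_1|<|\rho_2|$. For $y\le k$ we have $e^{-s}\approx1$. For $y\ge k$ we have $|N|\approx k^{-9k/10}=\eps^{36}$, so that $|N_1|\approx\eps^{38}$. Since $|N_2|\approx\eps^{2k}$, this proves \eqref{eq:sizes}, and hence (A1), (A3) and (A4).

For (A2) we use the identities
\[
\dot\rho_j=\frac{a_j'-y(a_j-ya_j')}{1+y^2},\qquad (a_j-ya_j')'=-ya_j'' .
\]
By \eqref{eq:ode}, $|a_ja_j''|\lesssim F_j$. Thus, as long as $|a_j'|\lesssim\eps$,
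\begin{equation}\label{eq:lag}
|\dot\rho_j(s)|\lesssim\eps e^{-s}+\int_0^se^{s'-s}\frac{F_j(s')}{|\rho_j(s')|}\,ds' .
\end{equation}
By \eqref{eq:sizes} the integrand is $\lesssim F_j(s)/|\rho_j(s)|$, and $s_0\lesssim1$. Hence $|\rho_j|^2|\xi_j|\lesssim F_j$. The bound for $\dot\xi_j$ then follows from \eqref{eq:axi}.
\end{proof}

\section{A priori long range estimates}\label{sec:long}

For $s\ge s_0$ put
\[
\nu_1=\kappa\frac{|a_1'|^{k-2}}{|a_2'|^k},\qquad \nu_2=\kappa|a_2'|^{2k-2},\qquad \Gamma=\Big|\frac{a_1'}{a_2'}\Big| .
\]
By the previous section, at $s_0$ we have
\[
\nu_1\approx\eps^{36},\qquad\nu_2\approx\eps^{2k-2},\qquad\Gamma=O(k^{-19/20}),\qquad|\xi_j|\lesssim\eps^{36},
\]
and $e^{-s_0}=o(|N_j|)$ for $j=1,2$. Therefore the inequalities
\begin{equation}\label{eq:boot2}
\Big|\frac{a_j'}{\rho_j}-1\Big|<k^{-2},\qquad e^{-s}<|N_j|,\qquad 2\nu_2<\nu_1<\eps,\qquad \Gamma<k^{-1/2}
\end{equation}
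hold at $s_0$.

While they hold, $N_1$ and $N_2$ agree with $(a_1'/a_2')^k$ and $(a_2')^{2k}$ up to factors $1+o(1)$. In particular $M_j=|N_j|(e^{-i\chi(\delta_j)}+o(1))$. Also $F_1\le2|N_1|$ and $F\le2(|N_1|+|N_2|)$. Since $\frac d{ds}\log a_j'=\bar a_ja_j''/(\bar\rho_ja_j')$, the system \eqref{eq:ode} gives
\begin{equation}\label{eq:slow}
\begin{split}
\frac d{ds}\log a_1'&=-\nu_1\big(e^{-i\chi(\delta_1)}+o(1)\big),\\
\frac d{ds}\log a_2'&=-\nu_2\big(e^{-i\chi(\delta_2)}+o(1)\big)+O(\Gamma^2\nu_1).
\end{split}
\end{equation}
The real parts of both parentheses lie in $[0.99,1.01]$.

\begin{Lem}\label{lem:long}
The solution exists and satisfies \eqref{eq:boot2} for all $s\ge s_0$. The path is admissible, and
\begin{equation}\label{eq:int}
-3k\nu_1^2\le\dot\nu_1\le-0.3\,k\nu_1^2,\qquad \int_{s_0}^\infty\Gamma^2\nu_1\,ds=o(1/k).
\end{equation}
\end{Lem}

\begin{proof}
Consider the maximal interval on which \eqref{eq:boot2} holds. The real parts of \eqref{eq:slow} give
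\[
-2\nu_1\le\dot\Gamma/\Gamma\le-0.4\,\nu_1 .
\]
So $\Gamma$ decreases, and $\int\Gamma^2\nu_1\,ds\le2\Gamma(s_0)^2=o(1/k)$. By \eqref{eq:slow} this implies $|a_2'|\le2\eps$. Since $\nu_1=\kappa\Gamma^{k-2}|a_2'|^{-2}$, we also get the first part of \eqref{eq:int}, so $\nu_1$ decreases. Next,
\[
\frac d{ds}\log\frac{\nu_2}{\nu_1}=(3k-2)\frac d{ds}\log|a_2'|-(k-2)\frac d{ds}\log|a_1'|\le k(1.1\,\nu_1-2.9\,\nu_2).
\]
This is negative when $\nu_2\ge0.4\,\nu_1$. Hence $\nu_2\le0.4\,\nu_1$.

The logarithmic derivatives of $|a_j'|$ are $O(\eps)$. Therefore each of the functions $|N_j|$, $F_j$ and $F_j/|\rho_j|$ changes by a factor of at most $Ce^{|s-s'|/4}$ between $s$ and $s'$. This improves the second inequality in \eqref{eq:boot2} and, with \eqref{eq:sizes}, proves (A3). In \eqref{eq:lag}, the integral over $[0,s_0]$ is $\lesssim e^{s_0-s}F_j(s_0)/|\rho_j(s_0)|$. Thus the whole right side of \eqref{eq:lag} is $\lesssim F_j(s)/|\rho_j(s)|$, that is, $|\rho_j|^2|\xi_j|\lesssim F_j$.

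The inequality $\nu_2\le\nu_1$ means $|a_1'|^{k-2}\ge|a_2'|^{3k-2}$, so $|a_1'|\ge|a_2'|^4$. It follows that
\[
\frac F{|\rho_1|^2}\lesssim\nu_1+|\rho_2|^{2k-8}\lesssim\eps,\qquad
|N_2|\lesssim\Gamma^{-2}|N_1|\lesssim|\rho_2|^{-6}|N_1| .
\]
The second estimate gives (A4), because $|N_2|^{1/8}\le|\rho_2|^6$. The first gives (A1) and $|\xi_j|\lesssim\eps$. By \eqref{eq:axi}, this completes the proof of (A2) and improves the first inequality in \eqref{eq:boot2}.

None of the inequalities in \eqref{eq:boot2} can therefore become an equality. On bounded intervals $a_j$ and $a_j'$ stay bounded and away from zero. So the maximal interval is $[s_0,\infty)$.
\end{proof}

\begin{proof}[End of the proof of Proposition~\ref{prop:ode}]
The imaginary parts of \eqref{eq:slow} give
\begin{align*}
\dot\delta_1&=k\big(\nu_1\sin\chi(\delta_1)-\nu_2\sin\chi(\delta_2)+o(1)\nu_1\big),\\
\dot\delta_2&=2k\nu_2\big(\sin\chi(\delta_2)+o(1)\big)+O(k\Gamma^2\nu_1).
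\end{align*}
Since $\nu_2<\nu_1/2$, we have $\dot\delta_1>0$ whenever $\delta_1\ge\frac1{10}$. So $\delta_1$ stays above $\frac1{10}$ once it exceeds this value. The first term in $\dot\delta_2$ is positive whenever $\delta_2\ge\frac1{20}$, and the absolute value of the second has integral $o(1)$ by \eqref{eq:int}. So $\delta_2$ stays above $\frac1{20}$ once it exceeds $\frac1{10}$. The same statements hold with the signs reversed. This proves (b).

By \eqref{eq:int}, $\nu_1\asymp_k1/s$. By \eqref{eq:slow} and \eqref{eq:int}, $\dot\nu_2/\nu_2$ is the sum of a term comparable to $-k\nu_2$ and an integrable term. Hence $\nu_2\asymp_k1/s$ as well. From the definitions of $\nu_1$ and $\nu_2$,
\[
|a_2'|\asymp_ks^{-1/(2k-2)},\qquad |a_1'|^{k-2}\asymp_ks^{-1}|a_2'|^k\asymp_ks^{-(3k-2)/(2k-2)} .
\]
Since $|\rho_j|$ and $|a_j'|$ are comparable, this proves (c).
\end{proof}

\begin{thebibliography}{99}
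\bibitem{BW88} P. Baird and J. C. Wood, Bernstein theorems for harmonic morphisms from $\R^3$ and $S^3$, \emph{Math. Ann.} 280 (1988), 579--603.
\bibitem{BS} P. Biernat and Y. Seki, Type II blow-up mechanism for supercritical harmonic map heat flow, \emph{Int. Math. Res. Not.} (2019), 407--456.
\bibitem{BCL} H. Brezis, J.-M. Coron and E. H. Lieb, Harmonic maps with defects, \emph{Comm. Math. Phys.} 107 (1986), 649--705.
\bibitem{dPKW} M. del Pino, M. Kowalczyk and J. Wei, On De Giorgi's conjecture in dimension $N\ge9$, \emph{Ann. of Math.} 174 (2011), 1485--1569.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{HLP} R. Hardt, F.-H. Lin and C.-C. Poon, Axially symmetric harmonic maps minimizing a relaxed energy, \emph{Comm. Pure Appl. Math.} 45 (1992), 417--459.
\bibitem{HV} M. A. Herrero and J. J. L. Vel\'azquez, Explosion de solutions d'\'equations paraboliques semilin\'eaires supercritiques, \emph{C. R. Acad. Sci. Paris S\'er. I} 319 (1994), 141--145.
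\bibitem{JL} J. Jendrej and A. Lawrie, Two-bubble dynamics for threshold solutions to the wave maps equation, \emph{Invent. Math.} 213 (2018), 1249--1325.
\bibitem{JLY} W. Jiang, C. Li and W. Yu, Prescribed singular sets for stationary harmonic maps, arXiv:2609.21443.
\bibitem{KM} K. Kim and F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flows and radial nonlinear heat equation, arXiv:2404.04247.
\bibitem{Lin} F.-H. Lin, Gradient estimates and blow-up analysis for stationary harmonic maps, \emph{Ann. of Math.} 149 (1999), 785--829.
\bibitem{LR} F.-H. Lin and T. Rivi\`ere, Energy quantization for harmonic maps, \emph{Duke Math. J.} 111 (2002), 177--193.
\bibitem{LW} F.-H. Lin and C. Wang, \emph{The Analysis of Harmonic Maps and Their Heat Flows}, World Scientific, 2008.
\bibitem{TZZ} H. Tao, J. Zhou and W. Zou, Continuous harmonic extensions and the relaxed Dirichlet energy in the three-ball, arXiv:2612.30079.
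\end{thebibliography}

\end{document}
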